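\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Local systems and Reeb chords of Legendrian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
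Arnold's chord conjecture predicts that a closed Legendrian in a closed contact manifold has a Reeb chord for every contact form. We prove it for Legendrian spheres in the cosphere bundle of an arbitrary closed manifold. When the base has infinite fundamental group we prove it for all simply connected Legendrians.
\end{abstract}

\tableofcontents

\section{Introduction}

We show that a Legendrian sphere in the cosphere bundle $S^*X$ of a closed manifold has a Reeb chord, with no condition on $X$ or on the contact form. This is a case of Arnold's chord conjecture \cite{Ar}, which is known in dimension three \cite{HT} and for boundaries of subcritical Weinstein domains \cite{Mo}. For cosphere bundles of higher dimension, the earlier results known to us restrict the base or the Legendrian isotopy class. Ritter \cite{Ri} treats certain Legendrians with exact fillings, and Bro\'ci\'c, Cant and Shelukhin \cite{BCS} treat the isotopy classes of conormal bundles. The closest work is that of Zhou \cite{Zh}. He finds a chord when the Hurewicz map $\pi_2(X)\to H_2(X)$ is non-zero and the Legendrian has trivial $\pi_2$, and also for aspherical Legendrians when $T^*X$ has a semi-dilation. More recently, \cite{BC} studies chord lengths using Viterbo restriction and \cite{GZ} proves the conjecture for $X=T^3$.

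Our starting point is the proof by Husin and Kragh \cite{HK} that a closed exact Lagrangian in $T^*X$ has vanishing Maslov class and is homology equivalent to $X$, a result first obtained in \cite{Ab,Kr}. That proof moves derived local systems from the Lagrangian to the base, tensors them with local systems on the base, and compares different lifts to the universal cover. The Reeb trace of a Legendrian $\Lambda$ without chords is an injectively immersed exact Lagrangian $\Lambda\times\R$ in a compact part of $T^*X$, and we use the same three ingredients to rule it out. We implement them with microlocal sheaves, by means of the doubling construction of Guillermou \cite{Gu} as developed in \cite{NS,KL}. Stretching a double for as long as there are no chords is also an idea from \cite{Gu}, and it is a sheaf version of Mohnke's argument. The use of a spherical class in Section~\ref{sec:algebras} is in the spirit of \cite{AFO,Zh}, where the class has degree two.

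Let $X$ be a closed connected manifold of dimension $n\geq 3$. A contact form for the standard contact structure on $S^*X$ is the same as a smooth function $h:T^*X\setminus X\to(0,\infty)$ which is homogeneous of degree one. We denote its Reeb flow by $\phi^s$. A \emph{chord} of a closed Legendrian $\Lambda\subset S^*X$ is a flow line of positive length with both ends on $\Lambda$. All Legendrians in the statements are closed and connected, and $p:\Lambda\to X$ is the projection.

\begin{theorem}\label{thm:main}
Every Legendrian homotopy sphere in $S^*X$ has a chord, for every contact form.
\end{theorem}

This follows from two more general statements, whose proofs are quite different. We call $\Lambda$ \emph{graded} if its Maslov class vanishes.

\begin{theorem}\label{thm:infinite}
Assume that $\pi_1(X)$ is infinite. If $\Lambda$ is graded and $\pi_1(\Lambda)\to\pi_1(X)$ has finite image, then $\Lambda$ has a chord for every contact form. In particular this holds for all simply connected $\Lambda$.
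\end{theorem}

\begin{theorem}\label{thm:finite}
Assume that $X$ is simply connected, that $\Lambda$ is graded and that $w_2(\Lambda)=p^*w_2(X)$. If some class $\beta\in H^j(X;\Q)$, $j\geq2$, is non-zero on $\pi_j(X)$ and satisfies $p^*\beta=0$, then $\Lambda$ has a chord for every contact form.
\end{theorem}

Theorem~\ref{thm:infinite} applies for example to all hyperbolic manifolds. Together with Zhou's theorem it also gives the whole conjecture for a family of contact five-manifolds.

\begin{corollary}\label{cor:three}
If $X$ is a closed three-manifold with $\pi_2(X)\neq0$, then every closed Legendrian in $S^*X$ has a chord for every contact form.
\end{corollary}

We do not prove the conjecture for all Legendrians in all cosphere bundles. Remark~\ref{rem:left} describes the algebraic problem that one meets over a simply connected base.

\section{Notation and conventions}\label{sec:notation}

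A small contact isotopy takes a closed Legendrian to a real analytic one (see \cite[Chapter 6]{CE}). As the contact form is arbitrary, we assume that $X$ and $\Lambda$ are real analytic. The letter $Y$ denotes $X$ or its universal cover, with the lifted Reeb flow. We work over a field $\F$ with the following conventions.
\begin{itemize}
\item Gradings are homological. The shift $[1]$ raises degrees, $\HH_i$ denotes homology sheaves, and the truncation triangle is $\tau_{\geq i}F\to F\to\tau_{<i}F$.
\item $\Sh(Y)$ is the stable $\infty$-category of sheaves of chain complexes. All functors are derived and $\Hom$ is the mapping complex. We use the theory of \cite{KS} for unbounded complexes, as allowed by \cite{RS}.
\item A \emph{local system} is a locally constant object of $\Sh(Y)$. These form a category $\Loc(Y)$, which models the path local systems of \cite{HK} and is equivalent to modules over $C_*\Omega Y$. We write $\PP_y$ for the free local system, so that $\Hom(\PP_y,E)\simeq E_y$ for $E\in\Loc(Y)$.
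\item $\MS(F)\subset S^*Y$ is the microsupport of $F$ away from the zero section, and $\Sh_Z(Y)$ consists of the sheaves with $\MS(F)\subset Z$.
\item \emph{Constructible} includes the condition that stalks have finite dimensional total homology. We write $\omega$ for the dualizing complex, $\mathbb D F=\sHom(F,\omega)$ and $F^\vee=\sHom(F,\F_Y)$.
\end{itemize}

\subsection{Results from microlocal sheaf theory}

We list the known results that we use. Here $\Lambda\subset S^*Y$ is a compact connected Legendrian.

\begin{enumerate}[label=\textbf{S\arabic*:},ref=S\arabic*,leftmargin=36pt]
\item\label{S:flow} (\cite{GKS}, \cite[Section 3]{Kuo}) Let $\psi_s$ be the contact isotopy of a family $h_s$ of homogeneous Hamiltonians, compactly supported in $S^*Y$ locally uniformly in $s$. It acts on $\Sh(Y)$ by equivalences which preserve compactness of supports, and $\MS(\psi_sF)=\psi_s\MS(F)$. The $\psi_sF$ are the slices of a sheaf on $Y\times\R$, and each non-zero covector $(\xi,\sigma)$ in the microsupport of that sheaf over time $s$ has $\xi\in\psi_s\MS(F)$ and $\sigma=-h_s(\xi)$.

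If $h_s\geq0$ there are natural continuation maps $\psi_sF\to\psi_{s'}F$ for $s\leq s'$, and their colimit is a shift of the proper pushforward of the family to $Y$. The cone of $F\to\psi_sF$ has microsupport in the support of the isotopy, and it vanishes if $\MS(F)$ misses that support. If $h_s>0$ on $\Lambda$, and $F,G\in\Sh_\Lambda(Y)$ with $F$ compactly supported, then $\Hom(F,G)\simeq\Hom(F,\psi_\epsilon G)$ for small $\epsilon>0$.

\item\label{S:push} (\cite[Theorem 1.16]{GS}) Let $u:Y\times\R\to Y$ be the projection. Every covector in the microsupport of $u_!F$ is the limit of a sequence $\xi_i$, where $(\xi_i,\sigma_i)$ is in the microsupport of $F$ and $\sigma_i\to0$.

\item\label{S:mu} (\cite[Part 10]{Gu}, \cite{JT,NS}) Assume that $\Lambda$ is graded. Assume also that $\F=\F_2$, or that $Y$ is simply connected and $w_2(\Lambda)=p^*w_2(Y)$. Then microlocal sheaves on $\Lambda$ are identified with $\Loc(\Lambda)$. Hence any sheaf $F$ whose microsupport near $\Lambda$ is contained in $\Lambda$ has a microlocalization $\mu F\in\Loc(\Lambda)$, with stalks $\mu_\lambda F$. The functor $\mu:\Sh_\Lambda(Y)\to\Loc(\Lambda)$ has kernel $\Loc(Y)$. It is $\Loc(Y)$-linear, so that it satisfies the projection formula $\mu(E\otimes F)\simeq p^*E\otimes\mu F$. The functor $\mu_\lambda$ is local near $p(\lambda)$ and preserves limits and colimits on $\Sh_\Lambda$. In particular $\mu_\lambda\sHom(E,F)\simeq\Hom(E_{p(\lambda)},\mu_\lambda F)$ if $E$ is locally constant near $p(\lambda)$.

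\item\label{S:double} (\cite[Part 11]{Gu}, \cite{NS}, \cite[Section 4]{KL}) Let $\Lambda$ be as in \ref{S:mu} and let $Z$ be a compact Legendrian disjoint from it. For small $\delta>0$ and any $M\in\Loc(\Lambda)$ there is a compactly supported sheaf $w$, the \emph{double}, with $\MS(w)\subset\Lambda\cup\phi^\delta\Lambda$ and $\mu w\simeq M$. It has the property that
\[
\mu:\Hom(w,G)\to\Hom(M,\mu G)
\]
is an isomorphism for every $G$ which is defined near $p(\Lambda)$ and the support of $w$, and has $\MS(G)\subset\Lambda\cup Z$. (Locally $w$ is the fiber of a continuation map $F\to\phi^\delta F$, and the isomorphism is the Sato--Sabloff triangle.)

\item\label{S:constr} (\cite[Chapter 8]{KS}, \cite[Section 4]{GPS}) If $\Lambda$ is real analytic, there is a triangulation of $Y$ such that each $F\in\Sh_\Lambda(Y)$ is constant on the open simplices. The cone of each generization map between stalks of $F$ is a finite extension of shifts of microstalks $\mu_\lambda F$. So if the microstalks and one stalk are finite dimensional, then $F$ is constructible.
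\end{enumerate}

\section{Local systems on a Legendrian without chords}\label{sec:adjoint}

In this section $\Lambda\subset S^*Y$ is as in \ref{S:mu} and has no chords. The Legendrians $\Lambda_s=\phi^s\Lambda$, $s\in\R$, are then pairwise disjoint. We write $K=p(\Lambda)$ for the front. A compact Legendrian $Z$, possibly empty, is called \emph{unreachable} if it misses $\Lambda_s$ for all $s\geq0$.

\begin{proposition}\label{prop:adjoint}
The functor $\mu:\Sh_\Lambda(Y)\to\Loc(\Lambda)$ has a fully faithful left adjoint $B$. If $Z$ is unreachable, then
\[
\mu:\Hom(BM,G)\to\Hom(M,\mu G)
\]
is an isomorphism for all $G\in\Sh_{\Lambda\cup Z}(Y)$.
\end{proposition}

The sheaf $BM$ is obtained from a double by letting its second boundary component flow forever. Since that component never stops, it leaves no microsupport in the limit.

\begin{proof}
Fix $M$ and $Z$, and let $w_\delta$ be the double from \ref{S:double}. Choose a smooth family of compactly supported functions $\chi_s:S^*Y\to[0,1]$, $s\geq\delta$, such that
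\begin{itemize}
\item $\chi_s=1$ near $\Lambda_s$,
\item $\chi_s=0$ near $\Lambda\cup Z$,
\item $\chi_s=0$ near $\Lambda_\delta$ when $s\geq2\delta$,
\end{itemize}
all locally uniformly in $s$. Let $\psi_{a,s}$ be the flow of $\chi_sh$ from time $a$ to time $s$. It takes $\Lambda_a$ to $\Lambda_s$. Put
\[
w_s=\psi_{\delta,s}w_\delta,\qquad b=\colim_{s\to\infty}w_s .
\]

We first prove a claim. Let $C$ be a compact set near which $\chi_s$ vanishes for all $s\geq a$, and assume $\MS(F)\subset C\cup\Lambda_a$. Then
\begin{equation}\label{eq:escape}
\MS\Big(\colim_{s\to\infty}\psi_{a,s}F\Big)\subset C .
\end{equation}
To see this, fix $a'\geq a$ and a smooth function $\theta$ with $\theta(r)=a'$ for $r\leq0$, $\theta'(r)>0$ for $r>0$ and $\theta'(r)=1$ for $r\geq1$. By \ref{S:flow} the colimit is a shift of the proper pushforward of the family $\psi_{a,\theta(r)}F$. A non-zero covector of this family either has $\xi\in C$, or has $\xi\in\Lambda_{\theta(r)}$ and $\sigma=-\theta'(r)h(\xi)$. Suppose that a sequence of the second kind has $\xi_i\to\xi\neq0$ and $\sigma_i\to0$. Then $\theta'(r_i)\to0$, so $\theta(r_i)\to a'$ and $\xi\in\Lambda_{a'}$. By \ref{S:push} the microsupport of the colimit lies in $C\cup\Lambda_{a'}$. Using two values of $a'$ gives \eqref{eq:escape}.

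With $F=w_\delta$ and $C=\Lambda$ the claim shows that $b\in\Sh_\Lambda(Y)$. Next let $Q$ be the cone of $w_\delta\to w_{2\delta}$. By \ref{S:flow} its microsupport misses $\Lambda$, so it lies in $\Lambda_\delta\cup\Lambda_{2\delta}$. The flow $\psi_{2\delta,s}$ fixes $w_\delta$. Hence the cone of $w_\delta\to b$ is $\colim_s\psi_{2\delta,s}Q$, and by the claim its microsupport lies in $\Lambda_\delta$. It follows that $M\simeq\mu w_\delta\to\mu b$ is an isomorphism.

Finally let $G\in\Sh_{\Lambda\cup Z}(Y)$. The continuation map $G\to\psi_{\delta,s}G$ is an isomorphism, so the equivalence $\psi_{\delta,s}$ identifies $\Hom(w_\delta,G)$ with $\Hom(w_s,G)$. By naturality of continuation maps the inverse is restriction along $w_\delta\to w_s$. Passing to the limit we get
\[
\Hom(b,G)\simeq\Hom(w_\delta,G)\simeq\Hom(M,\mu G).
\]
So $b$ corepresents $\Hom(M,\mu(-))$ on $\Sh_\Lambda(Y)$, and in particular it does not depend on $Z$. This defines the left adjoint $B$, and we have seen that its unit is an isomorphism.
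\end{proof}

Each class in a stalk of $BM$ appears after finite time. This gives a local version of the adjunction.

\begin{lemma}\label{lem:local}
Let $v\in H_*((BM)_y)$. There is a sheaf $w$ with a map $w\to BM$, and a compact set $C$ containing $y$, $K$ and the support of $w$, such that:
\begin{itemize}
\item The class $v$ is in the image of $H_*(w_y)$.
\item For every open $\Omega\supset C$ and $G\in\Sh_\Lambda(\Omega)$ there is a natural isomorphism $\Hom(w|_\Omega,G)\simeq\Hom(M,\mu G)$.
\item A map $BM|_\Omega\to G$ restricts on $w$ to the map corresponding to its microlocalization.
\end{itemize}
\end{lemma}

\begin{proof}
The class $v$ comes from some $w_s$, which we take as $w$. Let $C$ contain $y$, $K$, and for $t\leq s$ the support of $w_t$ and the projection of the support of $\chi_t$. Up to time $s$ the isotopy is compactly supported over $\Omega$. So the last paragraph of the previous proof applies in $\Omega$ and gives $\Hom(w_s,G)\simeq\Hom(w_\delta,G)\simeq\Hom(M,\mu G)$.
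\end{proof}

By adjunction there are no maps from $BM$ to a local system. Duality gives a vanishing statement in the other direction.

\begin{corollary}\label{cor:vanish}
If $m\in\Sh_\Lambda(Y)$ is constructible with compact support, then $\Hom(m,BM)=0$ for all $M$.
\end{corollary}

\begin{proof}
Let $\psi_s$ be the Reeb flow cut off outside a compact neighborhood of $\Lambda$, and let $\epsilon>0$ be small. The microsupports of $m$ and $\psi_\epsilon BM$ are disjoint. By \ref{S:flow} and \cite[Proposition 5.4.14]{KS},
\[
\Hom(m,BM)\simeq\Hom(m,\psi_\epsilon BM)\simeq\Gamma_c(Y;m^\vee\otimes\psi_\epsilon BM).
\]
By Verdier duality the linear dual of this complex is
\[
\Hom(\psi_\epsilon BM,m\otimes\omega)\simeq\Hom(BM,\psi_{-\epsilon}(m\otimes\omega)).
\]
The last sheaf has microsupport in $\Lambda_{-\epsilon}$, which is unreachable. So this complex vanishes by Proposition~\ref{prop:adjoint}.
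\end{proof}

\section{Non-vanishing at infinity}\label{sec:infinity}

In this section and the next we assume that Theorem~\ref{thm:infinite} fails, and we take $\F=\F_2$. Let $Y$ be the universal cover of $X$ and $\pi$ its deck group. We replace $\Lambda$ by a component of its preimage in $S^*Y$. This is compact and graded, and no Reeb flow line of positive length goes from $\Lambda$ to any translate $g\Lambda$. Fix $\lambda\in\Lambda$ and put
\[
b=B\PP_\lambda,\qquad c=B\F_\Lambda .
\]
Let $\bar\Lambda$ be the image of $\Lambda$ under $\xi\mapsto-\xi$. The flow of $\bar h(\xi)=h(-\xi)$ is conjugate to the reversed Reeb flow, so $\bar\Lambda$ has no chords for it. We get corresponding sheaves $\bar b$ and $\bar c$.

All four sheaves are locally constant away from the compact set $K$. We say that such a sheaf \emph{reaches} an end of $Y$ if it is non-zero on the component of $Y\setminus K$ containing that end. The local system $\F_\Lambda$ is built from $\PP_\lambda$ by shifts and colimits. So $c$ vanishes on any component where $b$ does, and likewise for $\bar c$ and $\bar b$.

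\begin{lemma}\label{lem:reach}
Each of $c$ and $\bar c$, and hence each of $b$ and $\bar b$, reaches some end.
\end{lemma}

\begin{proof}
As $K$ is compact and subanalytic, $Y\setminus K$ has finitely many components. If $c$ reaches no end, it therefore has compact support, and by \ref{S:constr} it is constructible. Corollary~\ref{cor:vanish} then gives $\Hom(c,c)=0$. This is impossible, since $\mu c\simeq\F_\Lambda$. The same argument applies to $\bar c$.
\end{proof}

\begin{lemma}\label{lem:twoends}
If $Y$ has exactly two ends, then every end is reached by $b$ or by $\bar b$.
\end{lemma}

\begin{proof}
Suppose that neither reaches the end $\epsilon_-$. Then $c$ and $\bar c$ vanish near $\epsilon_-$, so they are constructible by \ref{S:constr}. The sheaf $\mathbb D\bar c$ lies in $\Sh_\Lambda(Y)$ and has microlocal rank one. As $\F=\F_2$, its microlocalization is a shift of $\F_\Lambda$. By adjunction there is a map from $c$ to a shift of $\mathbb D\bar c$ which is an isomorphism under $\mu$. Its cone is a local system that vanishes near $\epsilon_-$, so the map is an isomorphism.

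Now $\Gamma_c(Y;c)$ is acyclic, since its dual is $\Hom(c,\omega)=0$. Also $\Gamma(Y;c)$ is acyclic, since it is a shift of $\Hom(\bar c,\omega)=0$. Hence
\begin{equation}\label{eq:end}
\colim_{C\text{ compact}}\Gamma(Y\setminus C;c)=0 .
\end{equation}
By Lemma~\ref{lem:reach} the sheaf $c$ reaches the other end $\epsilon_+$. Let $\HH_i(c)$ be its top non-zero homology sheaf near $\epsilon_+$. It is locally constant there, and by Lemma~\ref{lem:simply} it is constant on a smaller neighborhood of the end. A non-zero section of it defines a non-zero class of degree $i$ in \eqref{eq:end}, a contradiction.
\end{proof}

\begin{corollary}\label{cor:sequence}
There are components $U$ and $\bar U$ of $Y\setminus K$, with $b|_U\neq0$ and $\bar b|_{\bar U}\neq0$, and a sequence $g_i\in\pi$ with the following property. For every compact set $C$ and all large $i$,
\[
g_iC\subset U\qquad\text{and}\qquad C\subset g_i\bar U .
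\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:reach} there is an end $\epsilon$ reached by $b$ and an end $\bar\epsilon$ reached by $\bar b$. When there are exactly two ends, Lemma~\ref{lem:twoends} allows us to choose $\epsilon\neq\bar\epsilon$. Let $U$ and $\bar U$ be the components containing these ends. Lemma~\ref{lem:ends} provides a sequence with $g_i\to\epsilon$ and $g_i^{-1}\to\bar\epsilon$, and it has the required property.
\end{proof}

\section{Distant translates}\label{sec:translates}

Here we finish the case of an infinite fundamental group. By the previous section the forward wave front of $\Lambda$ reaches a distant translate $g\Lambda$, and the backward wave front of $g\Lambda$ reaches $\Lambda$. We show that this forces a flow line from $\Lambda$ to $g\Lambda$. If there is none, a functional on the backward wave front near $\Lambda$ extends to a global map. We find a class on which this map is non-zero near $\Lambda$ but zero near $g\Lambda$.

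\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
We keep the notation of Section~\ref{sec:infinity}. Choose points $y\in U$ and $\bar y\in\bar U$, and non-zero homogeneous classes $v\in H_*(b_y)$ and $\bar v\in H_d(\bar b_{\bar y})$. Lemma~\ref{lem:local} gives maps $w\to b$ and $\bar w\to\bar b$ and two compact sets. Choose neighborhoods $\Omega$ and $\bar\Omega$ of these sets which are interiors of compact connected submanifolds. Since $Y$ is simply connected and $\pi_1(\Omega)$ is finitely generated, there is a relatively compact open set $\Omega^+\supset\Omega$ in which all loops in $\Omega$ contract. By Corollary~\ref{cor:sequence} there is a $g\in\pi$ with
\[
g\bar\Omega\subset U\qquad\text{and}\qquad\Omega^+\subset g\bar U .
\]
Let $b'$, $w'$, $y'$ and $v'$ be the translates by $g$ of $\bar b$, $\bar w$, $\bar y$ and $\bar v$. The fronts $K$ and $gK$ are disjoint. Moreover $b'$ is locally constant on $\Omega^+$, and $b$ is locally constant on $g\bar\Omega$.

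Both $y$ and $y'$ lie in $U\cap g\bar U$. As $H_1(Y)=0$, the Mayer--Vietoris sequence for $Y\setminus K$ and $Y\setminus gK$ shows that they are joined by a path $\gamma$ which misses $K\cup gK$. Both $b$ and $b'$ are locally constant near $\gamma$. Let $v''\in H_d(b'_y)$ be the non-zero class obtained by transporting $v'$ along $\gamma$.

We now construct the global map. Put $E=\tau_{\geq d}(b'|_\Omega)$. The sheaf $\HH_d(E)$ is constant by the choice of $\Omega^+$. So there is a map $f:E\to\F_\Omega[d]$ with $f(v'')=1$. Let $x=p(\lambda)$. Complexes over a field split, so $f_x$ extends to a map $\hat f:b'_x\to\F[d]$. Consider
\[
G=\sHom(b',b[d]).
\]
Near each point one of $b'$ and $b$ is locally constant. Hence $\MS(G)\subset\Lambda\cup g\Lambda$, and $g\Lambda$ is unreachable. By Proposition~\ref{prop:adjoint} and \ref{S:mu},
\[
\Hom(b,G)\simeq\mu_\lambda G\simeq\Hom(b'_x,\mu_\lambda b[d]).
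\]
Let $1\in\mu_\lambda b$ be the class corresponding to the identity of $b$. The element $\hat f\otimes1$ defines a map $b\to G$, or equivalently a map
\[
\Psi:b\otimes b'\to b[d].
\]

We first compute $\Psi$ at $y$. Over $\Omega$ we have two maps $w\otimes E\to b[d]$. One is the restriction of $\Psi$. The other is the tensor product of $w\to b$ with $f$. They are adjoint to maps from $w$ to $\sHom(E,b[d])$, which lies in $\Sh_\Lambda(\Omega)$. Under the isomorphism of Lemma~\ref{lem:local} both correspond to
\[
f_x\otimes1\in\Hom(E_x,\mu_\lambda b[d]),
\]
so they agree. Since $v$ lifts to $w_y$ and $v''$ lifts to $E_y$, we get
\begin{equation}\label{eq:nonzero}
\Psi_y(v\otimes v'')=v\neq0 .
\end{equation}

We then compute $\Psi$ at $y'$. Over $g\bar\Omega$ it is adjoint to a map $b'\to\sHom(b,b[d])$, and the target is a local system there. By Lemma~\ref{lem:local} every map from $w'$ to a local system on $g\bar\Omega$ vanishes. Since $v'$ lifts to $w'_{y'}$, we get
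\begin{equation}\label{eq:zero}
\Psi_{y'}(e\otimes v')=0\qquad\text{for all }e\in H_*(b_{y'}).
\end{equation}

Along $\gamma$ the map $\Psi$ is a map of local systems, so it commutes with parallel transport. Taking $e$ to be the transport of $v$, we see that \eqref{eq:nonzero} contradicts \eqref{eq:zero}.
\end{proof}

\section{A local system of algebras}\label{sec:algebras}

From here on $X$ is simply connected, so there are no translates to compare. In their place we use a local system of algebras, whose modules behave differently on $X$ and on $\Lambda$. This section is purely topological.

\begin{proposition}\label{prop:algebra}
Let $\beta$ be as in Theorem~\ref{thm:finite}. There is a field $\F$ and a local system of dgas $\RR$ on $X$, whose stalk $R$ has finite dimensional homology, such that:
\begin{itemize}
\item There is an augmentation $p^*\RR\to\F_\Lambda$, and the resulting $R$-module $\F$ is not perfect.
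\item Every locally constant $\RR$-module on $X$ has free stalks.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\sigma:S^j\to X$ on which $\beta$ is non-zero. The monodromy along $\sigma$ gives, for each local system $E$, an operator $\partial$ of degree $j-1$ on the homology of the stalk at the base point. It is the operator in the Wang sequence, and it satisfies the Leibniz rule for tensor products. We will construct $\RR$ so that
\[
R\simeq\F[f]/f^r,\qquad |f|=1-j,\qquad \partial f=d\in\F\setminus\{0\},
\]
where $r=2$ when $j$ is even, and $r$ is the characteristic of $\F$ when $j$ is odd.

Assume that $j$ is even, and take $\F=\Q$. After multiplying $\beta$ by an integer, it is given by a map $X\to K(\Z,j)$ whose composition with $p$ is null-homotopic. Let $\RR$ be the local system of fiberwise cochains on the homotopy fiber of this map. Its stalk is $C^*(K(\Z,j-1);\Q)$, an exterior algebra on one generator $f$, and $\partial f=\pm\langle\beta,\sigma\rangle$. A lift of $p$ to the homotopy fiber gives the augmentation.

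Assume that $j$ is odd. Then $K(\Q,j)$ is a mapping telescope of self-maps of $S^j$ of non-zero degree. By compactness, $\beta$ and a null-homotopy of $p^*\beta$ factor through a finite stage. So there is a map $\rho:X\to S^j$ such that $\rho\sigma$ has degree $d\neq0$ and $\rho p$ is null-homotopic. Choose a prime $r$ not dividing $d$, and put $\F=\F_r$ and $R=\F[f]/f^r$. Let $e$ generate $H^{j-1}(S^{j-1})$. Since $(f+e)^r=f^r+rf^{r-1}e=0$, the formula $f\mapsto f+e$ defines a map of dgas
\[
R\to R\otimes H^*(S^{j-1})\simeq R\otimes C^*(S^{j-1})
\]
which lifts the identity of $R$. This is a based map from $S^{j-1}$ to the space of dga automorphisms of $R$. Using it as a clutching function gives a local system of dgas on $S^j$ whose Wang operator takes $f$ to $\pm1$. Let $\RR$ be its pullback by $\rho$. Then $\partial f=\pm d$, and $p^*\RR$ is constant, hence augmented.

In both cases $\F\otimes_R\F$ has infinite dimensional homology, so $\F$ is not perfect.

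Now let $E$ be a locally constant $\RR$-module and let $V$ be the homology of its stalk. We show that $\ker f=f^{r-1}V$ on $V$. Let $z\in\ker f$, and assume that $z=f^{i-1}z_i$ for some $1\leq i<r$, which is trivially true for $i=1$. Then $f^iz_i=0$, and applying $\partial$ gives
\[
0=i(\partial f)f^{i-1}z_i\pm f^i\partial z_i .
\]
As $i\,\partial f$ is invertible in $\F$, it follows that $z\in f^iV$. By induction $z\in f^{r-1}V$. Hence $V$ is free over $\F[f]/f^r$, and lifting a basis shows that the stalk is a free $R$-module.
\end{proof}

For any sheaf $G$ of $\RR$-modules, let $JG$ be the cone of the action map $\RR\otimes G\to G$. We get a natural map $\vartheta:G\to JG$, with iterates
\[
\vartheta^N:G\to J^NG .
\]
The same definition applies to $p^*\RR$-modules on $\Lambda$ and to $R$-modules. It is compatible with $\mu$ and with taking stalks, by the projection formula.

\begin{corollary}\label{cor:nilpotent}
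There is an $N$ such that $\vartheta^N=0$ on every locally constant $\RR$-module on $X$. On the $R$-module $\F$ no iterate $\vartheta^N$ vanishes.
\end{corollary}

\begin{proof}
Cover $X$ by $N$ contractible open sets. On each of them a locally constant module $E$ is free, so $\RR\otimes E\to E$ splits and $\vartheta$ vanishes. The same holds for all $J^iE$. If one map of sheaves of modules vanishes on an open set $V_1$ and the next vanishes on $V_2$, then their composition vanishes on $V_1\cup V_2$. So $\vartheta^N=0$ on $E$.

The fiber of $\vartheta^N:\F\to J^N\F$ is a finite extension of the modules $R\otimes J^i\F$, so it is perfect. If $\vartheta^N=0$, then $\F$ is a retract of this fiber, which contradicts Proposition~\ref{prop:algebra}.
\end{proof}

\section{Bounded models}\label{sec:bounded}

Let $X$ be simply connected, and let $\Lambda\subset S^*X$ be as in \ref{S:mu} and without chords. Put $c=B\F_\Lambda$. We call a map $c\to m$ a \emph{model} if its cone is a local system, so that $m\in\Sh_\Lambda(X)$ and $\mu m\simeq\F_\Lambda$. In this section we construct a model which is bounded above and is an $\RR$-module.

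By \ref{S:constr} the cones of the finitely many generization maps of $c$ are finite dimensional, and every model has the same cones. So we may fix $a>0$ such that $\HH_i(m)$ is locally constant for every model $m$ and all $|i|\geq a$. In particular $m_0=\tau_{<a}c$ is a model.

\begin{lemma}\label{lem:finite}
The sheaf $m_0$ is constructible.
\end{lemma}

\begin{proof}
The truncation $\tau_{<-a}c$ is a local system, so the map to it from $c$ vanishes. Hence it is zero, and $c$ is bounded below.

Suppose that some $\HH_i(c)$ has an infinite dimensional stalk, and take $i$ minimal. Then $\Gamma(X;\tau_{<i}c)$ is finite dimensional. We also have $\Gamma(X;c)=0$ by Corollary~\ref{cor:vanish}. So the bottom homology group
\[
H_{i-n}\Gamma(X;\tau_{\geq i}c)=H^n(X;\HH_i(c))
\]
is finite dimensional.

On the other hand, this group is computed by the simplicial cochain complex of the triangulation in \ref{S:constr}. In the quotient of the category of vector spaces by the finite dimensional ones, all generization maps of $\HH_i(c)$ are isomorphisms. As $X$ is simply connected, the coefficient system becomes constant in that category. So $H^n(X;\HH_i(c))$ is isomorphic there to a stalk of $\HH_i(c)$, a contradiction.
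\end{proof}

\begin{lemma}\label{lem:orthogonal}
If $m$ is a model with $\HH_i(m)=0$ for all $i\geq a$, then $\Hom(m,c)=0$.
\end{lemma}

\begin{proof}
The map $c\to m$ factors through $m_0$. The cone of $m_0\to m$ is a local system which is bounded above. It is the colimit of its truncations $\tau_{\geq-i}$, and each of these is a finite extension of direct sums of shifts of $\F_X$. Both $\Hom(m_0,c)$ and $\Hom(\F_X,c)$ vanish by Lemma~\ref{lem:finite} and Corollary~\ref{cor:vanish}, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:model}
Let $\RR$ be as in Proposition~\ref{prop:algebra}. Then $c$ is an $\RR$-module such that $\mu c$ is the augmentation module $\F_\Lambda$. There is a map of $\RR$-modules $c\to m$ which is a model with $\HH_i(m)=0$ for all $i\geq a$.
\end{proposition}

\begin{proof}
A local system on $X$ with finite dimensional stalks is a finite extension of shifts of $\F_X$. So the thick subcategory generated by $c$ is closed under tensoring with such local systems. On this subcategory $\mu$ is fully faithful and linear over them. Hence the module structure on $\mu c=\F_\Lambda$ lifts to $c$.

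Fix $y\in X$ and start with $m^{(0)}=c$. Suppose that we have a model $m^{(l)}$ which is an $\RR$-module. Then $\tau_{\geq a}m^{(l)}$ is a local system. So each class of degree $i\geq a$ in the stalk of $m^{(l)}$ at $y$ is represented by a map $\PP_y[i]\to m^{(l)}$. This extends to a module map $\RR\otimes\PP_y[i]\to m^{(l)}$. Let $m^{(l+1)}$ be the cone of the sum of all these maps. It is again a model, and so is $m=\colim_lm^{(l)}$. For $i\geq a$ the sheaf $\HH_i(m)$ vanishes at $y$ and is locally constant, so it is zero.
\end{proof}

\begin{remark}\label{rem:left}
Let $P$ be the cone of $c\to m_0$. Since $\Hom(c,P)=0$ and $\Hom(m_0,c)=0$, the complex $\Hom(P,P)\simeq\Hom(m_0,m_0)$ is finite dimensional. On local systems $P$ corepresents $\Hom(m_0,-)$, which commutes with sums, so $P$ is a perfect $C_*\Omega X$-module. It is infinite dimensional, because $c$ cannot be constructible by Corollary~\ref{cor:vanish}. So the chord conjecture holds for all graded Legendrians in $S^*X$ if $C_*(\Omega X;\F_2)$ has no such module. This is a Koszul dual form of the Auslander--Reiten problem for $C^*(X)$, which we cannot settle in general.
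\end{remark}

\section{Proof of main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that $\Lambda$ has no chords. Take $\F$ and $\RR$ from Proposition~\ref{prop:algebra}, $N$ from Corollary~\ref{cor:nilpotent} and $m$ from Proposition~\ref{prop:model}. We have a triangle of $\RR$-modules
\[
c\to m\to E
\]
in which $E$ is locally constant. By naturality the composition
\[
m\xrightarrow{\ \vartheta^N\ }J^Nm\to J^NE
\]
factors through $\vartheta^N:E\to J^NE$, which is zero. So $\vartheta^N$ lifts to a module map $m\to J^Nc$.

By the bar resolution, $\Hom_\RR(m,J^Nc)$ is the totalization of the complexes $\Hom(\RR^{\otimes i}\otimes m,J^Nc)$. As sheaves, $\RR^{\otimes i}\otimes m$ is a finite extension of shifts of $m$, and $J^Nc$ is a finite extension of shifts of $c$. So all these complexes vanish by Lemma~\ref{lem:orthogonal}, and $\vartheta^N=0$ on $m$.

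Applying $\mu_\lambda$, we find that $\vartheta^N=0$ on the $R$-module $\F$. This contradicts Corollary~\ref{cor:nilpotent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $n\geq3$, the homotopy sphere $\Lambda$ is simply connected, hence graded. If $\pi_1(X)$ is infinite, Theorem~\ref{thm:infinite} applies.

If $\pi_1(X)$ is finite, we lift $\Lambda$ to the universal cover. Chords of the lift project to chords of $\Lambda$, so we may assume that $X$ is simply connected. The classes $w_2(\Lambda)$ and $p^*w_2(X)$ both vanish. For $n>3$ this is because $H^2(\Lambda;\F_2)=0$, and for $n=3$ it is because $\Lambda$ and $X$ are spin.

Let $j\geq2$ be minimal with $H^j(X;\Q)\neq0$, which exists as $H^n(X;\Q)\neq0$. By the rational Hurewicz theorem any non-zero $\beta\in H^j(X;\Q)$ is non-zero on $\pi_j(X)$. By Poincar\'e duality $H^{n-1}(X;\Q)=0$, so $j\neq n-1$ and $p^*\beta=0$. Now Theorem~\ref{thm:finite} applies.
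\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
We may assume that $\Lambda$ is connected. The group $\pi_1(X)$ is infinite, since otherwise the universal cover would be a homotopy sphere. If $\pi_1(\Lambda)$ is finite, then $\Lambda$ is graded and Theorem~\ref{thm:infinite} applies.

Otherwise the surface $\Lambda$ and all its covers have trivial $\pi_2$. By \cite{Zh}, a closed Legendrian with trivial $\pi_2$ in $S^*Q$ has a chord for every contact form, provided that $\pi_2(Q)\to H_2(Q)$ is non-zero. So it is enough to find a finite orientable cover $Q$ of $X$ containing a non-separating sphere. We may assume that $X$ is orientable, and then it contains an essential embedded sphere. If this sphere separates, then $X=X_1\#X_2$, where the groups $\pi_1(X_i)$ are non-trivial and residually finite (see \cite{AFW}). Choose non-trivial finite quotients $G_i$ of them. In the cover with deck group $G_1\times G_2$, the graph dual to the lifts of the sphere contains a cycle. So one of the lifts is non-separating.
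\end{proof}

\appendix

\section{Ends of the universal cover}

Let $\pi=\pi_1(X)$ be infinite and let $Y$ be the universal cover. We use the following classical facts. The space $Y$ has one, two or infinitely many ends. It has two ends exactly when $\pi$ is virtually $\Z$. If it has infinitely many, then no end is fixed by all of $\pi$ (see for example \cite{Wo}). We write $g_i\to\epsilon$ if $g_io$ converges to the end $\epsilon$, where $o$ is any base point.

\begin{lemma}\label{lem:ends}
Let $\epsilon$ and $\bar\epsilon$ be ends of $Y$, assumed distinct if there are exactly two. Then there is a sequence in $\pi$ with $g_i\to\epsilon$ and $g_i^{-1}\to\bar\epsilon$.
\end{lemma}

\begin{proof}
With one end any sequence of distinct elements works. With two ends we use the powers of an element of infinite order or of its inverse. So assume that there are infinitely many.

We first note that if $a_i\to\alpha$, $a_i^{-1}\to\alpha'$ and $x_i\to\zeta\neq\alpha'$, then $a_ix_i\to\alpha$. Indeed, choose a compact connected set $C\ni o$ which separates $\zeta$ from $\alpha'$. The union of $C$ with the component of $Y\setminus C$ containing $\zeta$ is connected. For any compact $D$ and large $i$, this union contains $o$ and $x_io$ and misses $a_i^{-1}D$. So $a_io$ and $a_ix_io$ lie in the same component of $Y\setminus D$.

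By cocompactness we may choose $a_i\to\epsilon$ and $c_i\to\bar\epsilon$. After passing to subsequences, $a_i^{-1}\to\alpha'$ and $c_i^{-1}\to\beta'$ for some ends $\alpha'$ and $\beta'$. As no end is fixed, there is a $t\in\pi$ with $t\beta'\neq\alpha'$. By the previous paragraph, $g_i=a_itc_i^{-1}$ tends to $\epsilon$ and $g_i^{-1}=c_it^{-1}a_i^{-1}$ tends to $\bar\epsilon$.
\end{proof}

\begin{lemma}\label{lem:simply}
If $Y$ has two ends, then every neighborhood of an end contains a smaller one whose loops contract in the first.
\end{lemma}

\begin{proof}
Let $t\in\pi$ have infinite order. Choose a smooth proper function $\nu:Y\to\R$ with $\nu(ty)=\nu(y)+1$, for which the integers are regular values. We consider the end where $\nu\to+\infty$, the other being symmetric. As $\nu^{-1}(0)$ is a closed manifold and $Y$ is simply connected, there is an integer $D$ such that every loop in $\nu^{-1}(0)$ contracts in $\nu^{-1}[-D,D]$.

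Let $k$ be an integer. A loop in $\{\nu>k+D\}$ bounds a disc in $Y$ which is transverse to the level $k+D$. The component of the part above that level which contains the boundary is a disc with holes. Each hole is bounded by a loop in $\nu^{-1}(k+D)$, and so it can be filled in $\{\nu\geq k\}$.
\end{proof}

\end{document}
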